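\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\haus{\mathcal H}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\ep{\varepsilon}
\def\cof{\operatorname{cof}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\area{\operatorname{area}}
\def\Deg{\operatorname{Deg}}
\def\inte{\operatorname{int}}
\def\id{\operatorname{id}}
\def\INV{\mathrm{(INV)}}
\def\N{\mathrm{(N)}}
\def\step#1{\par\smallskip\underline{#1}:\ }

\begin{document}
\title[Strong approximation of weak limits in $W^{1,2}$]{Weak limits of homeomorphisms in $W^{1,2}$: strong approximation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_m$ be homeomorphisms between bounded domains in $\R^3$ with prescribed boundary data, converging weakly in $W^{1,2}$ to $f$. Dole\v{z}alov\'a, Hencl and Molchanova consider two energies, one with a cofactor term and one with a distortion term, whose boundedness forces $f$ to satisfy the $\INV$ condition. Under the same assumptions we prove that $f$ is locally a \emph{strong} $W^{1,2}$ limit of bi-Lipschitz homeomorphisms. For bi-Lipschitz data on a Lipschitz domain the approximation is global and keeps the boundary values, and we obtain a characterization of the weak limits.
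\end{abstract}

\maketitle

\section{Introduction}

Weak limits of Sobolev homeomorphisms are natural deformations in Nonlinear Elasticity, and one would like to know how far they can be from homeomorphisms. In the plane they are also strong limits, by results of Iwaniec and Onninen \cite{IO} and De Philippis and Pratelli \cite{DPP}. This is false for the Dirichlet energy in $\R^3$. Strong limits of bi-Lipschitz homeomorphisms satisfy the $\INV$ condition of M\"uller and Spector \cite{MS}, in the form given to it by Conti and De Lellis \cite{CDL}, whereas weak limits may violate it \cite{CDL,DHM}.

The $\INV$ condition is recovered for stronger energies. Write $K_f=|Df|^3/J_f$ and
\begin{align*}
\F(f)&=\int_\Omega\bigl(|Df|^2+A(|\cof Df|)+\varphi(J_f)\bigr)\,dx,\\
\G(f)&=\int_\Omega\bigl(|Df|^2+K_f^{1/2}+\varphi(J_f)\bigr)\,dx.
\end{align*}
The relevant growth conditions are
\begin{gather}
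\varphi\text{ is positive and convex on }(0,\infty),\quad \lim_{t\to0+}\varphi(t)=\infty,\label{phi}\\
A\text{ is positive and convex},\quad\lim_{t\to\infty}A(t)/t=\infty,\label{A}\\
\lim_{t\to\infty}\varphi(t)/t=\infty.\label{phi2}
\end{gather}
The two main theorems of Dole\v{z}alov\'a, Hencl and Molchanova \cite[Theorems 1.1 and 1.2]{DHMo}, which build on \cite{DHM}, say the following for $n=3$. Let $f_m\colon\overline\Omega\to\overline{\Omega'}$ be homeomorphisms with common boundary values and $J_{f_m}>0$ a.e., let $f_m\rightharpoonup f$ in $W^{1,2}$, and assume \eqref{phi} and \eqref{A}. Then $f$ satisfies $\INV$ in each of two cases:
\begin{itemize}
\item $\F(f_m)$ is bounded and the $f_m$ satisfy the Lusin $\N$ condition;
\item $\G(f_m)$ is bounded, the domains are Lipschitz and $\varphi(2t)\approx\varphi(t)$.
\end{itemize}
With $\N$ and \eqref{phi2}, the energy is also lower semicontinuous and $f$ has an a.e.\ inverse, in $W^{1,1}$ and in $BV$ respectively.

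Injectivity a.e.\ and the lower semicontinuity of Neohookean energies have since been obtained under weaker assumptions by Bouchala, Hencl and Zhu \cite{BHZ}, Kalayanamit \cite{K} and Campbell, Dole\v{z}alov\'a and Hencl \cite{CDH}; see also \cite{BHMR} for the relaxation problem. These results describe properties that the limit inherits. We show that, under the assumptions of \cite{DHMo}, the planar conclusion itself holds: the limit is a strong limit.

\begin{thm}\label{main}
Let $\Omega,\Omega'\subset\R^3$ be bounded domains and let $\varphi$ satisfy \eqref{phi}. Let $f_m\in W^{1,2}(\Omega,\R^3)$ be homeomorphisms of $\Omega$ onto $\Omega'$ with $J_{f_m}>0$ a.e.\ and
\begin{equation}\label{key}
\sup_m\int_\Omega\bigl(|Df_m|^2+\varphi(J_{f_m})\bigr)\,dx<\infty,
\end{equation}
and let $f_m\rightharpoonup f$ in $W^{1,2}$. Assume one of the following:
\begin{enumerate}[\rm(a)]
\item the sequence $\cof Df_m$ is equiintegrable;
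\item $\sup_m\int_\Omega K_{f_m}^{1/2}<\infty$, or $\int_\Omega K_f^{1/2}<\infty$.
\end{enumerate}
Then $f$ satisfies $\INV$ if and only if for every domain $U\subset\subset\Omega$ there are uniformly bounded bi-Lipschitz maps $g_k\colon U\to\R^3$ with $g_k\to f$ strongly in $W^{1,2}(U,\R^3)$. In particular, such $g_k$ exist under the assumptions of either \cite[Theorem 1.1]{DHMo} or \cite[Theorem 1.2]{DHMo} with $n=3$.

Moreover, suppose that $\Omega$ is Lipschitz and that the $f_m$ are homeomorphisms of $\overline\Omega$ which agree on $\partial\Omega$ with a bi-Lipschitz homeomorphism $f_0\colon\overline\Omega\to\overline{\Omega'}$. Then there are bi-Lipschitz homeomorphisms $g_k\colon\overline\Omega\to\overline{\Omega'}$ with
$$
g_k=f_0\text{ on }\partial\Omega\qquad\text{and}\qquad g_k\to f\text{ strongly in }W^{1,2}(\Omega,\R^3).
$$
\end{thm}

This conclusion is strong enough to give a converse to \cite[Theorem 1.2]{DHMo}.

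\begin{thm}\label{char}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $f_0\colon\overline\Omega\to\overline{\Omega'}$ be a sense preserving bi-Lipschitz homeomorphism. Let $\mathcal A$ be the class of $W^{1,2}$ homeomorphisms $\overline\Omega\to\overline{\Omega'}$ which satisfy $\N$, have positive Jacobian a.e.\ and equal $f_0$ on $\partial\Omega$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $f$ is a weak $W^{1,2}$ limit of $f_m\in\mathcal A$ with $\sup_m\F(f_m)<\infty$, for some $A$ and $\varphi$ satisfying \eqref{phi}--\eqref{phi2};
\item $J_f>0$ a.e., $\int_\Omega J_f=|\Omega'|$, and $f$ is a strong $W^{1,2}$ limit of bi-Lipschitz maps $g_k\in\mathcal A$.
\end{enumerate}
They also hold if {\rm(i)} holds with $\G$ in place of $\F$. In {\rm(ii)} we have $J_{g_k}\to J_f$ strongly in $L^1(\Omega)$, and $g_k^{-1}$ converge strongly in $W^{1,1}(\Omega',\R^3)$ to the a.e.\ inverse of $f$.
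\end{thm}

We add some remarks on the assumptions. The exponent $1/2$ in (b) cannot be lowered in the last part of Theorem \ref{main}. Indeed, for each $a<2$, \cite[Theorem 1.2]{DHM} gives a sequence with identity boundary values and bounded $\int(|Df_m|^2+J_{f_m}^{-a})$ whose limit violates $\INV$, and by Young's inequality these examples bound $\int K_{f_m}^s$ for any given $s<1/2$. For a constant sequence, Theorem \ref{main} is an instance of the Ball--Evans approximation problem (see \cite{HP} for the plane). We claim no priority for that special case, our subject being limits, which need be neither continuous nor uniform.

Three questions remain. Our proof uses three-dimensional topology and says nothing for $n\ge4$. We obtain $\F(g_k)\to\F(f)$ for suitable $A$ and $\varphi$ but not for prescribed ones, so the question in \cite[Remark 5.4]{DHMo} is not settled. Finally, we do not know whether the first equivalence in Theorem \ref{main} holds without (a) or (b).

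We use several known ideas. The division into good and bad cubes is familiar from planar approximation \cite{HP}, and the reduction to skeleta from White \cite{W}. Lemma \ref{smooth} is a homeomorphic variant of the Federer--Fleming deformation. Capping small cells and using the distortion to exclude narrow necks go back to \cite{DHM}.

Section \ref{prel} collects known facts. Section \ref{geom} shows that it suffices to control lengths of edges and areas of possibly singular faces of a grid. We choose the grid in Section \ref{grid}, construct the approximation in Section \ref{constr} and prove Theorem \ref{char} in Section \ref{appl}.

\section{Preliminaries}\label{prel}

Matrices carry the operator norm, $C$ denotes absolute constants, and $S^3=\R^3\cup\{\infty\}$. A \emph{complex of mesh $r$} is a finite connected union $X$ of closed cubes of the lattice $r\Z^3$. We write $X^1$ for the union of its edges $e$ and $X^2$ for the union of its faces $\sigma$. Embeddings of a compact set are understood to be defined on a neighbourhood of it. For a Lipschitz map $w$ of a face, $\area(w)$ is counted with multiplicity.

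\subsection{Properties of the limit}
In Theorem \ref{main} we have $J_f\ge0$ a.e.\ by \cite{HO} and $J_f\ne0$ a.e.\ by \cite[Lemma 2.3]{DHMo}. Hence $f$ is injective outside a null set by \cite[Theorem 1.1]{BHZ}. For $v=f$ or $v=f_m$ the area formula gives
\begin{equation}\label{pre}
|v^{-1}(E)\cap\{J_v\ge\lambda\}|\le|E|/\lambda .
\end{equation}
Together with H\"older's inequality it also gives
$$
\int_\Omega|\nabla(\psi\circ v)|\le\Bigl(\int_\Omega K_v^{1/2}\Bigr)^{2/3}\|\nabla\psi\|_{L^3},\qquad\psi\in C_c^\infty(\R^3),
$$
and the left-hand side is weakly lower semicontinuous in $v$. Take logarithmic cut-off functions $0\le\psi_\eta\le1$, equal to $1$ on $\overline B(0,\eta)$ and supported in $B(0,\sqrt\eta)$, with $\|\nabla\psi_\eta\|_{L^3}\to0$. Then either form of (b) implies
\begin{equation}\label{neck}
\lim_{\eta\to0}\ \sup_{y\in\R^3}\|\psi_\eta(f-y)\|_{W^{1,1}(\Omega)}=0 .
\end{equation}

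\subsection{Degree and the $\INV$ condition}
For a ball $B$ and $f\in W^{1,2}(\partial B)\cap L^\infty$, the degree is defined by
$$
\int_{\R^3}\Deg(f,B,y)\operatorname{div}\mathbf u(y)\,dy=\int_{\partial B}(\mathbf u\circ f)\cdot(\cof Df)\nu\,d\haus^2 .
$$
It is an integer-valued $BV$ function with variation at most $C\int_{\partial B}|D_\tau f|^2$, and for Lipschitz maps it is the usual degree \cite{CDL}. When $J_f>0$ a.e., the $\INV$ condition means that for each centre and a.e.\ small radius, $\Deg(f,B,f(x))$ is nonzero for a.e.\ $x\in B$ and zero for a.e.\ $x\in\Omega\setminus B$.

\begin{lemma}\label{deg}
Let $g_k$ be uniformly bounded and Lipschitz on $\partial B$, and injective and locally Lipschitz on an open set $G$. Let $g_k\to f$ in $W^{1,2}(G)$ and in $W^{1,2}(\partial B)$, where $J_f>0$ a.e. If $\deg(g_k,B,\cdot)\ne0$ on $g_k(G)$ for all $k$, then $\Deg(f,B,f(x))\neq0$ for a.e.\ $x\in G$. The same holds with $=0$ in both places.
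\end{lemma}

\begin{proof}
The degrees converge as distributions and are bounded in $BV$, so they converge in $L^1$. Let $D$ be the set where $\Deg(f,B,\cdot)\ne0$, respectively $=0$. Then $|g_k(G)\setminus D|\to0$. Fatou's lemma gives $\int_G\psi(f)J_f\le\int_D\psi$ for all $0\le\psi\in C_c(\R^3)$, so $f(x)\in D$ for a.e.\ $x\in G$.
\end{proof}

Strong convergence passes to a.e.\ sphere along a subsequence. Thus Lemma \ref{deg} proves the ``if'' part of Theorem \ref{main}.

\subsection{Topological tools}
We need four classical facts.
\begin{enumerate}[(T1)]
\item A homeomorphism between open subsets of $\R^3$ is a uniform limit of diffeomorphisms. If it is a diffeomorphism near a relatively closed set, they may be taken equal to it on that set \cite{Mo,Mu}.
\item Let $K\subset O\subset\R^3$, with $K$ compact and $O$ open, and let $\ep>0$. Every smooth embedding of $O$ which is uniformly close enough to the identity agrees on $K$ with a diffeomorphism of $\R^3$ that is supported in $O$ and $\ep$-close to the identity. This is \cite[Theorem 5.1]{EK} followed by (T1).
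\item Let $W\subset S^3$ be a compact smooth domain with connected complement. Two finite systems of disjoint properly embedded smooth discs in $W$ which agree near $\partial W$ are carried onto each other by a diffeomorphism equal to the identity near $\partial W$. Indeed, $W$ is irreducible by Alexander's theorem, and the usual innermost disc argument applies \cite{He}.
\item Let $W$ be a Riemannian $3$-manifold. A smooth Jordan curve in $\partial W$ which is contractible in $W$ bounds a properly embedded disc (Dehn's lemma \cite{He}). If $W$ is compact with strictly convex boundary, the curve bounds a disc of least area among all singular discs, this disc is smooth and properly embedded, and disjoint curves give disjoint discs (Meeks and Yau \cite{MY1,MY2}).
\end{enumerate}

\section{Lengths of edges and areas of faces}\label{geom}

\subsection{Reparametrization}

\begin{lemma}\label{repar}
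Let $g$ be a smooth embedding into $\R^3$ of a square $\sigma$ in {\rm(i)}, and of a cube $c$ of side $r$ in {\rm(ii)}.
\begin{enumerate}[\rm(i)]
\item Let $\gamma$ be the reparametrization of $g|_{\partial\sigma}$ with constant speed on each edge, and let $\ell$ be its length. Then $\gamma$ extends to a bi-Lipschitz map $w$ of $\sigma$ onto $g(\sigma)$ with $\int_\sigma|Dw|^2\le C(\haus^2(g(\sigma))+\ell^2)$.
\item Each bi-Lipschitz map $w$ of $\partial c$ onto $g(\partial c)$ extends to a bi-Lipschitz map of $c$ onto $g(c)$ with $\int_c|Dw|^2\le Cr\int_{\partial c}|D_\tau w|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After scaling and a fixed bi-Lipschitz change of variables, we may regard the parameter domain as a disc with two collars $\partial\sigma\times[0,1]$ attached. Put $\zeta=g^{-1}\circ\gamma$ and let $p$ be the radial projection of $\partial\sigma$ onto a smooth convex curve inside $\sigma$. On the outer collar use $g((1-t)\zeta+t\,p\circ\zeta)$. If the curve is close to $\partial\sigma$, this map and its inner boundary values have energy at most $C\ell^2$. What remains of $g(\sigma)$ is a smooth disc $D$ with boundary length $\ell_1\le2\ell$.

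Identify a very thin collar of $\partial D$ with $(\R/\ell_1\Z)\times[0,H\ell_1]$, using arc length and a multiple of the distance from $\partial D$. There is a Riemannian metric on $D$ which dominates the Euclidean one, equals four times the product metric on this collar, and has area at most $C(\haus^2(D)+H\ell^2)$. On the part over $[0,\ell_1]$ interpolate the arc length coordinate linearly to one of constant speed. This costs $C\ell^2$.

The remaining disc $D'$ has a collar conformal to $\{s\le|z|<1\}$, where $s=e^{-2\pi(H-1)}$. Attach the disc $\{|z|<s\}$ and map the resulting sphere conformally onto the Riemann sphere by $\Upsilon$, where $\Upsilon(z)=z+O(z^2)$ has no pole in $\{|z|<1\}$. By Koebe's theorem $|\Upsilon'(z)-1|\le C|z|$ for $|z|\le1/2$. So if $H$ is a large absolute constant, a cut-off in $\{s\le|z|\le2s\}$ turns $\Upsilon$ into a $2$-quasiconformal diffeomorphism equal to the identity for $|z|\le s$. Its inverse parametrizes $D'$ by a round disc, with constant speed on the boundary and with energy at most $C$ times the Riemannian area.

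(ii) Let $c=[-1,1]^3$ and $\zeta=g^{-1}\circ w$, and let $\|\cdot\|$ be the maximum norm. Use $g(\lambda(\|x\|)\zeta(x/\|x\|))$, where $\lambda$ is piecewise linear with values $0,1-\kappa,1$ at $0,\kappa,1$. The gradients are dominated by a multiple of $1/\|x\|\in L^2(c)$. As $\kappa\to0$ they tend to the gradient of $w(x/\|x\|)$, which obeys the estimate.
\end{proof}

\subsection{Smoothing}

\begin{lemma}\label{local}
Let $\phi$ be a topological embedding of a closed ball $V$ centred at $0$, let $P$ be an equatorial disc and let $L$ be a line with $\phi(P)\cap L=\{\phi(0)\}$. Every smooth embedding $\tilde\phi$ close enough to $\phi$ can be changed inside $V$ to a smooth embedding under which the image of $P$ meets $L$ at most once, and transversally.
\end{lemma}

\begin{proof}
Take a ball $b\subset\subset\phi(\inte V)$ centred at $\phi(0)$ and a disc $\Delta\subset P$ about $0$ with $\phi(\Delta)\subset\subset b$. These inclusions persist for $\tilde\phi$, and $\tilde\phi(P\setminus\Delta)$ misses $L$. We may assume that $\partial b$ is transversal to $\tilde\phi(P)$.

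Consider the outermost circles of $P\cap\tilde\phi^{-1}(\partial b)$. Exactly one surrounds $\Delta$. The images of the others are contractible in $\R^3\setminus L$, so they do not separate the two points of $L\cap\partial b$ in $\partial b$. Fix one of these points. The image of each outermost circle bounds a disc in $\partial b$ which misses it, and these discs are nested or disjoint. Push them slightly into $b$ to make them disjoint, use them in place of the corresponding subdiscs of $\tilde\phi(P)$, and round the corners. The new disc meets $L$ as required. Now apply (T3) in $\tilde\phi(V)$.
\end{proof}

\begin{lemma}\label{smooth}
Let $u$ be a topological embedding of an open set containing finitely many closed lattice squares $\tau$. Suppose that their images have finite $\haus^2$ measure and the images of their edges $e$ have finite length. For each $\ep>0$ there is a smooth embedding $g$ with $|g-u|<\ep$ such that, for all $e$ and $\tau$,
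$$
\haus^1(g(e))<3\haus^1(u(e))+\ep,\qquad\haus^2(g(\tau))<3\haus^2(u(\tau))+\ep .
$$
\end{lemma}

\begin{proof}
The multiplicity functions of the projections of $u(e)$ to the coordinate axes have integrals at most $\haus^1(u(e))$. The analogous statement holds for $u(\tau)$ and the coordinate planes. Riemann sums of an integrable function converge to its integral in mean with respect to the shift. So there is a shifted lattice of arbitrarily small mesh $s$, with lines $Y^1$ and planes $Y^2$, such that
\begin{equation}\label{count}
s\,\#(u(e)\cap Y^2)<3\haus^1(u(e))+\ep,\qquad s^2\,\#(u(\tau)\cap Y^1)<3\haus^2(u(\tau))+\ep .
\end{equation}
We also require that $Y^1$ miss the images of the edges and $Y^2$ those of the vertices.

Surround the finitely many intersection points by small disjoint neighbourhoods and approximate $u$ by a smooth $g_0$ using (T1). Near a point of $u(\tau)\cap Y^1$ apply Lemma \ref{local} to $u$ and $g_0$. Near a point of $u(e)\cap Y^2$ apply it to $u^{-1}$ and $g_0^{-1}$. The first changes do not affect the edges, and the second take place away from $Y^1$. We obtain a smooth $g_1$ which satisfies \eqref{count} with transversal intersections.

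Let $S(y)=(\theta_1(y_1),\theta_2(y_2),\theta_3(y_3))$, where $\theta_i$ fixes the $i$-th coordinates of the lattice and $\theta_i'=\kappa+(1-\kappa)b_i$. Here $b_i\geq0$ is a periodic sum of narrow bumps of mass $s$ centred at these coordinates. If $N_i$ and $N_{ij}$ are the multiplicities of the projections of $g_1(e)$ and $g_1(\tau)$, then
$$
\haus^1(Sg_1(e))\le\sum_i\int\theta_i'N_i,\qquad\haus^2(Sg_1(\tau))\le\sum_{i<j}\iint\theta_i'\theta_j'N_{ij}.
$$
By transversality the multiplicities are constant near each lattice value. Choose the bumps narrow and then $\kappa>0$ small, and put $g=S\circ g_1$.
\end{proof}

\subsection{Fillings}
Let $g$ be a smooth embedding of a complex $X$. A \emph{filling} of a face $\sigma$ is a Lipschitz map $w_\sigma\colon\sigma\to\R^3$ which equals $g$ near $\partial\sigma$ and maps $\sigma\setminus\partial\sigma$ into $\R^3\setminus g(X^1)$. It need not be injective.

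\begin{lemma}\label{fill}
Let every face have a filling with values in an open ball $B$. There is a smooth embedding $\hat g\colon X\to S^3$, equal to $g$ near $X^1$, with either one of the following properties.
\begin{enumerate}[\rm(i)]
\item $\hat g(\sigma)\subset B$ and $\haus^2(\hat g(\sigma))\le2\area(w_\sigma)$ for all $\sigma$. In addition, $\hat g(\sigma)=w_\sigma(\sigma)$ for a given family of affine fillings with disjoint relative interiors.
\item $\diam\hat g(\sigma)\le4^kD$ for all $\sigma$, provided that the fillings have diameters less than $D$ and fall into $k$ classes, each consisting of fillings with disjoint images.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the image under $g$ of a standard smooth open neighbourhood of $X^1$. If it is thin enough, each $w_\sigma$ contracts the curve $g(\sigma)\cap\partial O$ outside $O$. By (T3) it suffices to span these curves by suitable disjoint discs outside $O$. Such discs can be bent near their boundaries to agree with $g(\sigma)$, with arbitrarily small change of area.

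(i) A conformal factor close to $1$ with large outer normal derivative makes the boundary of $\overline B\setminus O$ strictly convex. Thus (T4) gives disjoint discs of areas less than $\frac32\area(w_\sigma)$. Use the flat discs for the given family and make the other discs transversal to them. An intersection circle which is innermost on a flat disc bounds a planar disc $\Delta$ and a subdisc of one of the others. The latter projects onto a set containing $\Delta$, so its area is at least $\haus^2(\Delta)$. Replace it by a parallel copy of $\Delta$. Finitely many such steps remove all intersections, with arbitrarily small increase of area.

(ii) Dehn's lemma gives an embedded disc in an arbitrarily small neighbourhood of each filling. Add the classes one at a time. Make each new class disjoint from the discs already chosen by the same innermost circle replacement, changing only the new discs. A new disc receives pieces only near old discs that it originally met. So a bound $D'$ for the old diameters gives the bound $D+2D'$ for the new ones.
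\end{proof}

\subsection{Squeezing}

\begin{lemma}\label{squeeze}
For each $\Lambda\ge1$ there is $\delta\in(0,\Lambda^{-2}/30)$ with the following property. Let $T$ be affine with $|DT|,|(DT)^{-1}|\le\Lambda$. Let $P$ be a finite union of edges of $r\Z^3$ and let $P(s)$ be its open $s$-neighbourhood. There are diffeomorphisms $S_\kappa$, supported in $T(P(r/2))$, which preserve the image under $T$ of every vertex, edge, face and cube. As $\kappa\to0$ they converge in $C^1$ to a $C$-Lipschitz map $S_0$ which sends $T(P(\delta r))$ into $T(P)$, and $T(B(v,3\delta r))$ to $T(v)$ for each vertex $v\in P$.
\end{lemma}

\begin{proof}
Let $t=r/(10\Lambda)$ and let $\lambda$ be smooth and nondecreasing, with $\lambda=0$ on $[0,1]$ and $\lambda=1$ on $[2,\infty)$. Near each vertex $a$ of $T(P)$ put $F_1(a+y)=a+\lambda(|y|/t)y$. Near each edge of $T(P)$, with $s$ the coordinate along it and $y$ orthogonal to it, put
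$$
F_2(s,y)=\bigl(s,\ (1-\zeta(s)+\zeta(s)\lambda(|y|/t'))\,y\bigr).
$$
Here $0\le\zeta\le1$ vanishes within $t/8$ of the ends, equals $1$ at distance at least $t/4$ from them, and $|\zeta'|\le C/t$. Elsewhere $F_1$ and $F_2$ are the identity. If $t'/t$ is small in terms of $\Lambda$, the tubes are disjoint and each meets only the cells containing its edge. Take
$$
S_\kappa=(\kappa\id+(1-\kappa)F_1)\circ(\kappa\id+(1-\kappa)F_2),\qquad\delta=t'/(4\Lambda r).\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{main}: choice of the grid}\label{grid}

From now on we use only the following: \eqref{key} with $\varphi\ge0$ and $\varphi(0+)=\infty$, the positivity of $J_f$, the injectivity a.e.\ of $f$, and (a) or \eqref{neck}.

Passing to a subsequence, we assume that $f_m\to f$ a.e.\ and in $L^2$, that $|Df_m|\rightharpoonup\overline G$ in $L^2$, and that $(|Df_m|^2+\varphi(J_{f_m}))\,dx$ converge weakly-$*$ to a measure $\mu$. By the usual truncation lemma \cite[Lemma 2.3]{FMP} we may also write
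$$
|Df_m|=G_m+H_m,\qquad G_m^2\text{ equiintegrable},\qquad 0\le H_m\to0\text{ in }L^1.
$$
Put $E_m=G_m^2+|\cof Df_m|$ in case (a) and $E_m=G_m^2$ in case (b). In both cases $E_m$ is equiintegrable.

\subsection{A random diffeomorphism}
Fix a domain $U\subset\subset\Omega$. We use three scales: a small $R$, then $r=R/N$ and $d=r/M$ with integers $N$ and $M$. The cubes of $R\Z^3$ meeting $\overline U$ are called \emph{blocks}. Let $X$ be their union, regarded as a complex of mesh $r$.

Let $\chi$ be a smooth radial bump, strictly decreasing in the radius on $B(0,2)$ and zero outside. Put
$$
\Phi(x)=x+\xi+d\sum_{v\in\Z^3}\chi(x/d-v)\,\xi_v,\qquad u=f_m\circ\Phi .
$$
The vectors $\xi$ and $\xi_v$ are independent, $\xi$ is uniform in $[0,r]^3$, and the $\xi_v$ are uniform in a fixed ball, so small that $|\Phi-\id-\xi|<d/10$ and $|D\Phi-I|<1/10$. We record five properties.
\begin{enumerate}[(P1)]
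\item The law of $\Phi(x)$ has density at most $r^{-3}$ and is carried by $B(x,2r)$. So if a measure $\nu$ on $X$ gives mass at most $Cr^3$ to each cube, then $\E\int w\circ\Phi\,d\nu\le C\int_\Omega w$ for $w\ge0$.
\item For fixed scales and $\beta>0$, the pairs $(\Phi(x),\Phi(x'))$ with $x,x'\in X$ and $|x-x'|\ge\beta$ have uniformly bounded joint densities. Indeed, the translates of $\chi$ separate points, so by compactness some $\xi_v$ enters $\Phi(x)-\Phi(x')$ with a coefficient bounded away from zero. This difference does not involve $\xi$.
\item Given $\xi$ and any family of the $\xi_v$ with $|x/d-v|\ge1$, the conditional density of $\Phi(x)$ is at most $Cd^{-3}$.
\item On a fixed segment, $f_m\circ\Phi$ and a representative of $f\circ\Phi$ are almost surely absolutely continuous and obey the chain rule. For a fixed compact set $S$ in a plane parallel to a coordinate plane, almost surely $\haus^2(u(S))\le2\int_S|\cof Df_m|\circ\Phi$. To see this, fix the $\xi_v$ and recall that a $W^{1,2}$ homeomorphism maps $\haus^2$-null subsets of a.e.\ plane in a parallel family to $\haus^2$-null sets \cite{CHM}. Apply this in a chart that flattens the parallel translates of the graph containing $\Phi(S)$.
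\item If $w_m\to0$ in $L^2$ and $w_m$ is bounded in $W^{1,2}$, then $\max_e|w_m\circ\Phi|\to0$ in probability for each fixed segment $e$. This follows from (P1), since the square of the maximum is at most $C_e\int_e(|w_m|^2+|w_m||Dw_m|)\circ\Phi$.
\end{enumerate}

\subsection{Good blocks}
For a block $Q$, let $Q_j$ be the closed concentric cube of side $R-2jr$. Let $T_Q$ be the affine map such that $f-T_Q$ and its gradient have mean zero on $Q$, and put $\tilde T_Q(x)=T_Q(x+\xi)$. Given $\Lambda\ge1$, we call $Q$ \emph{good} if
\begin{enumerate}[(G1)]
\item $|DT_Q|\le\Lambda$ and $|(DT_Q)^{-1}|\le\Lambda$;
\item every smooth embedding $g$ uniformly close enough to $u$ agrees near $X^1\cap Q$ with a smooth embedding $\hat g\colon Q\to\R^3$ such that $|\hat g-\tilde T_Q|<C_\Lambda d$;
\item $u(X^1\setminus\inte Q)$ does not meet $T_Q(Q_4)$.
\end{enumerate}
Otherwise $Q$ is \emph{bad}. The constant $C_\Lambda$ depends only on $\Lambda$ and comes from the next proof. Condition (G2) is the essential one. The convergence of $f_m$ is not uniform, so images of faces may have long thin tentacles, and we must withdraw them without moving the edges.

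\begin{lemma}\label{good}
For $N$ large in terms of $\Lambda$ and for every $M$,
$$
\limsup_{R\to0}\limsup_{m\to\infty}\E\Bigl|\bigcup_{Q\text{ bad}}Q\Bigr|\le\bigl|\{\max(|Df|,|(Df)^{-1}|)\ge\Lambda\}\bigr| .
$$
\end{lemma}

\begin{proof}
By Fatou's lemma it suffices to consider a.e.\ $x_0$ with $|Df(x_0)|<\Lambda$ and $|Df(x_0)^{-1}|<\Lambda$, and to show that a block $Q\ni x_0$ is good with probability tending to $1$. Limits are taken first in $m$ and then in $R$. We may assume that $x_0$ is an $L^2$-Lebesgue point of $Df$, a point of $L^2$-differentiability of $f$ and a point of finite density of $\mu$. Then (G1) holds for small $R$. After rescaling, (P5) shows that on any fixed segment of the rescaled block
\begin{equation}\label{unif}
R^{-1}\max|u-T_Q\circ\Phi|\to0\quad\text{in probability.}
\end{equation}

\step{Step 1. Condition (G2)}
Rescale so that $d=1$. In this step $C'$ may depend on $x_0,\Lambda,N,M$. In the limit considered,
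\begin{equation}\label{loc}
\int_{2Q}\bigl(|Df_m|^2+\varphi(J_{f_m})\bigr)\le C'.
\end{equation}
Regard $Q$ as a complex of mesh $1$ and let $Z$ be the union of its edges. Fix a face $\sigma$ of it, let $y$ be the image of its centre under $\tilde T_Q$, and put $t=7\Lambda$. For small $\beta$ let $\sigma_\beta$ consist of the points of $\sigma$ at distance at most $\beta$ from $\partial\sigma$. Let $S$ be the set of points of $\overline B(y,2t)\setminus B(y,t)$ lying on a ray from $y$ that meets $u(\sigma_\beta)\setminus B(y,t)$. By (P1) and (P4),
\begin{equation}\label{shadow}
\E|S|\le Ct\,\E\haus^2(u(\sigma_\beta))\le C'\beta .
\end{equation}
The set $S$ depends only on $\xi$ and on the $\xi_v$ with $\dist(v,\sigma)\le2$. Condition on these, and let $Z'$ be the part of $Z$ at distance more than $4$ from $\sigma$. By (P3), the conditional expectation of $\haus^1(u(Z')\cap S)$ is at most
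$$
C'\int_{2Q\cap f_m^{-1}(S)}|Df_m|\le C'|2Q\cap f_m^{-1}(S)|^{1/2}.
$$
By \eqref{pre}, \eqref{loc} and \eqref{shadow}, the expectation of the right-hand side tends to zero with $\beta$, uniformly. By \eqref{unif}, $u(Z\setminus Z')\subset B(y,t)$ with probability tending to $1$.

So for small $\beta$ we have $\haus^1(u(Z)\cap S)<t$ with probability as close to $1$ as we wish. In that event there is a ball $b=B(y,t')$, $t<t'<2t$, with
\begin{equation}\label{rays}
u(Z)\cap S\cap\partial b=\emptyset .
\end{equation}
We may assume that this happens for all faces, and that $|u-T_Q\circ\Phi|<\beta/(10\Lambda)$ on $Z$ and on the boundaries of the inner squares $\sigma\setminus\sigma_\beta$.

Let $g$ be close to $u$ and let $\pi$ be the nearest point projection onto $\overline b$. On $\sigma_\beta$ put $w_\sigma=\pi\circ g$. By \eqref{rays} and compactness, the points moved by $\pi$ do not land on $g(Z)$. On the inner square let $w_\sigma$ be $T_Q\circ\Phi$ plus a Lipschitz extension of the boundary values of $g-T_Q\circ\Phi$ with the same supremum. This also misses $g(Z)$, because the images under $T_Q\circ\Phi$ of the inner square and of $Z$ are at least $\beta/(2\Lambda)$ apart. Hence $w_\sigma$ is a filling with values in $B(y,2t)$.

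These balls are disjoint for distinct faces congruent modulo $k\Z^3$, where $k>4t\Lambda$. So Lemma \ref{fill}(ii) gives $\hat g$ which maps the boundary of each unit cube $c$ into a ball about a point of $\tilde T_Q(c)$, with radius depending only on $\Lambda$. For large $N$ some vertex of $Z$ is mapped outside this ball. By injectivity $\hat g(c)$ is then the bounded side of $\hat g(\partial c)$, and (G2) follows.

\step{Step 2. Condition (G3)}
Up to a null set, $\Omega$ is a countable union of compact sets $K$ such that $f$ is injective on $K$, agrees there with a $C^1$ map, and $|f^{-1}(f(K))\setminus K|=0$. The image under $f$ of the measure $\overline G\,dx$ restricted to $\Omega\setminus K$ does not charge $f(K)$. So its density vanishes a.e.\ on $f(K)$, and by \eqref{pre} we may assume that $x_0\in K$ and that the density vanishes at $f(x_0)$.

Put $V=T_Q(Q_3)$. The inverse of $f|_K$ is continuous, and on $Q$ the map $T_Q$ differs by $o(R)$ from the invertible tangent map of $f|_K$ at $x_0$. Therefore $K\cap f^{-1}(V)\subset Q_2$ for small $R$, and
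$$
\int_{f^{-1}(V)\setminus Q_2}\overline G=o(R^3).
$$
The set $\Phi(X^1\setminus\inte Q)$ misses $Q_2$, and $V$ is closed. So (P1) gives
$$
\limsup_m\E\,\haus^1\bigl(u(X^1\setminus\inte Q)\cap V\bigr)\le Cr^{-2}\,o(R^3)=o(r).
$$
By \eqref{unif}, with probability tending to $1$ the set $u(X^1\cap\partial Q)$ misses $V$. Every point of $X^1\setminus\inte Q$ can be joined to $\partial Q$ within $X^1\setminus\inte Q$. So if (G3) fails, the length above is at least $r/\Lambda$. The probability of this tends to zero.
\end{proof}

\subsection{Fillings of small area}
This is the only place where (a) or (b) is used.

\begin{lemma}\label{cost}
Fix $R,N,M$. There is a measure $\nu$ on $X$, giving mass at most $Cr^3$ to each cube, such that for all large $m$ the following holds with probability more than $3/4$. There are smooth embeddings $g$, arbitrarily close to $u$ near $X$, and fillings $w_\sigma$ with values in the convex hull of $g(X)$, such that every cube $c$ of $X$ satisfies
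\begin{equation}\label{costeq}
r\sum_{e\subset c}\haus^1(g(e))^2+r\sum_{\sigma\subset c}\area(w_\sigma)\le C\int_c(E_m\circ\Phi)\,d\nu+Cr^3 .
\end{equation}
\end{lemma}

\begin{proof}
For a fixed segment $e$, (P4) gives
\begin{equation}\label{edge}
\haus^1(u(e))^2\le C\haus^1(e)\int_eG_m^2\circ\Phi+C\Bigl(\int_eH_m\circ\Phi\Bigr)^2,
\end{equation}
and the last term tends to zero in probability. In case (a), take $g$ from Lemma \ref{smooth}, $w_\sigma=g|_\sigma$ and $\nu=r^2\haus^1|_{X^1}+r\haus^2|_{X^2}$.

In case (b), divide the faces into squares $\tau$ of a small side $\rho$, and let $Z$ be the union of their boundaries. For $z\in X^2$ let $y_z$ be the mean of $f$ over $B(\Phi(z),\rho)$. Put
$$
D=\{z\in X^2:\ \dist(y_z,f\circ\Phi(X^1))\le\eta\},\qquad I_m=\int_D|Df_m|^2\circ\Phi\,d\haus^2 .
$$

We first choose $\eta$. Write $W_y=r^{-1}\psi_\eta(f-y)+2|\nabla(\psi_\eta(f-y))|$. If $z\in D$, the one-dimensional Sobolev inequality on an edge gives $\int_{X^1}W_{y_z}\circ\Phi\ge1$. Use (P1) when $\dist(z,X^1)<\beta$. Otherwise use this inequality and (P2), noting that $y_z$ is a function of $\Phi(z)$. We get
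$$
\E I_m\le C'\beta+C'_\beta\sup_y\int_\Omega W_y,
$$
with constants independent of $\eta$, $\rho$ and $m$. By \eqref{neck} we can fix $\beta$ and then $\eta$ so that $I_m\le r^2$ with probability at least $0.95$, for all $\rho$ and $m$.

Next we choose $\rho$. Let $\mathcal M\in L^2$ be the maximal function of $|Df|$. For a.e.\ $x$, the value $f(x)$ differs by at most $C\rho\mathcal M(x)$ from the mean of $f$ over any ball of radius $\rho$ centred in $B(x,4\rho)$. Hence, almost surely, for all $\tau$ and $z\in\tau$,
$$
\max_{\partial\tau}|f\circ\Phi-y_z|\le C\int_{\partial\tau}\mathcal M\circ\Phi\le C\rho^{1/2}+C\Bigl(\rho\int_Z(\mathcal M-\rho^{-1/2})_+^2\circ\Phi\Bigr)^{1/2}.
$$
The last bracket has expectation at most $Cr^{-1}\int(\mathcal M-\rho^{-1/2})_+^2$, which tends to zero with $\rho$. Fix $\rho$ so that all these maxima are below $\eta/4$ with probability at least $0.95$.

By (P5), $|u-f\circ\Phi|<\eta/4$ on $Z$ with probability tending to $1$. Suppose that all three events occur, and take $g$ from Lemma \ref{smooth} applied to the squares $\tau$. If $\tau\subset D$, put $w_\sigma=g$ on $\tau$. This includes all squares meeting $X^1$, and these squares contribute area at most $Cr^2$.

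If there is $z\in\tau\setminus D$, then $g(\partial\tau)$ lies in $B(y_z,\eta/2)$, and this ball misses $g(X^1)$. On such a square let $w_\sigma$ be the cone over $g|_{\partial\tau}$ from one of its points. Its area is at most $\haus^1(g(\partial\tau))^2$. Now \eqref{edge} gives \eqref{costeq} with $\nu=r^2\haus^1|_{X^1}+r\rho\,\haus^1|_Z$.
\end{proof}

\section{Proof of Theorem \ref{main}: the approximation}\label{constr}

\step{Step 1. Outline of the proof}
In the central part of each good block we straighten the edges. We have no bound on the derivative of the straightening map, so we then squeeze its support onto the straight edges, where it contributes no area. Next we replace all faces by flat squares or discs of small area. Finally we reparametrize. The result is affine on most of each good block and has small energy elsewhere.

\step{Step 2. Choice of parameters}
Let $\ep>0$. Choose $\lambda\ge1$ with $\sup_m\int_\Omega(E_m-\lambda)_+<\ep$. Choose $\Lambda$ so that the right-hand side in Lemma \ref{good} is less than $\ep/\lambda$. Take $\delta$ from Lemma \ref{squeeze} and put $j=6+\lceil2\Lambda^2\rceil$. Choose $N$ as in Lemma \ref{good}, with $N>2j$ and $j|\Omega|/N<\ep/\lambda$.

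We call $Q_j$ the \emph{core} of a good block $Q$, and we put $P_Q=X^1\cap Q_j$. By (T2), applied in units of $r$, we can choose $M$ independently of $R$ with the following property. For each $\hat g$ as in (G2) there is a diffeomorphism $\omega_Q$ supported in $P_Q(\delta r)$ such that
\begin{equation}\label{omega}
\omega_Q=\tilde T_Q^{-1}\circ\hat g\ \text{ on }P_Q(\delta r/2),\qquad|\omega_Q-\id|<\frac{\delta r}{10},\qquad|\tilde T_Q^{-1}\circ\hat g-\id|<\frac{\delta r}{10}.
\end{equation}
Now take $R<\ep$ small and then $m$ large. We may assume that
\begin{equation}\label{affine}
\sum_Q\|\tilde T_Q-f\|^2_{W^{1,2}(Q)}<\ep .
\end{equation}
Let $Y$ be the union of the cubes of $X$ which lie in no core. By Lemma \ref{good}, (P1) and Chebyshev's inequality we can fix $\Phi$ so that the conclusion of Lemma \ref{cost} holds and
\begin{equation}\label{small}
|Y|\le C\ep/\lambda,\qquad\int(E_m-\lambda)_+\circ\Phi\,d\nu\le C\ep .
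\end{equation}
Take $g$ and $w_\sigma$ from Lemma \ref{cost}, with $g$ so close to $u$ that (G2) applies and (G3) holds for $g$ in every good block.

\step{Step 3. Straightening the edges}
The sets $\tilde T_Q(Q_{j-1})$, for $Q$ good, are pairwise disjoint. Indeed, a point of $\tilde T_{Q'}(Q'_{j-1})$ is within $2\Lambda r$ of $g(X^1\cap Q')$. If it also lay in $\tilde T_Q(Q_{j-1})$, then $g(X^1\cap Q')$ would meet $\tilde T_Q(Q_5)\subset T_Q(Q_4)$, contrary to (G3). All changes in the target will be supported in these sets, so we may treat one block at a time.

Write $T=\tilde T_Q$ and $P=P_Q$. Put $\Psi=T\circ\omega_Q^{-1}\circ T^{-1}$, so that $\Psi\circ g=T$ near $P$. With $S_\kappa$ from Lemma \ref{squeeze}, define
$$
g'=S_\kappa\circ\Psi\circ g\circ\zeta,\qquad w'_\sigma=S_\kappa\circ\Psi\circ w_\sigma\circ\zeta,\qquad\text{where }\zeta=T^{-1}\circ S_\kappa^{-1}\circ T .
$$
The diffeomorphism $\zeta$ preserves all cells. Thus $g'=T$ near $P$, and the $w'_\sigma$ are fillings for $g'$. We claim that for small $\kappa$
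\begin{equation}\label{after}
\haus^1(g'(e))\le C\haus^1(g(e)),\qquad\area(w'_\sigma)\le C\area(w_\sigma),
\end{equation}
and that
\begin{equation}\label{clear}
g'(X^1\setminus P)\cap T(Q_j)=\emptyset .
\end{equation}

The map $S_0\circ\Psi$ has rank at most one in $T(P(\delta r))$ and equals the $C$-Lipschitz map $S_0$ elsewhere. This gives the area bound.

An edge of $P$ becomes a straight segment of length at least $r/\Lambda$, and its endpoints move by at most $\Lambda\delta r/10<r/(4\Lambda)$. So its length at most doubles. Edges not contained in $Q$ are unchanged and miss $T(Q_j)$ by (G3).

It remains to consider a point $x\notin P$ on an edge of $Q$. If $g(x)\in T(P(\delta r))$, then $x$ is within $2\delta r$ of a vertex $v\in P$. By \eqref{omega} both $g(x)$ and $\Psi(g(x))$ then lie in $T(B(v,3\delta r))$. So $S_0\circ\Psi\circ g=S_0\circ g$ on the whole edge, which gives the length bound. Further, $\dist(x,Q_j)=\dist(x,P)$. By \eqref{omega}, the point $T^{-1}\Psi g(x)$ equals $x$ if this distance is less than $\delta r/2$, and it is always within $\delta r/5$ of $x$. So it lies outside $Q_j$. Since $S_\kappa$ preserves $T(Q_j)$, we obtain \eqref{clear}.

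\step{Step 4. Faces and cubes}
Let $g'$ be the embedding obtained after treating all good blocks. By \eqref{clear}, $\tilde T_Q|_\sigma$ is a filling for each face $\sigma$ of a core. Use these fillings in the cores and $w'_\sigma$ elsewhere. They all lie in a ball $B_0$ depending only on $\Omega'$.

Lemma \ref{fill}(i) gives a smooth embedding $g''\colon X\to S^3$. It maps each cube $c$ of a core onto $\tilde T_Q(c)$, since the other side of $\tilde T_Q(\partial c)$ contains images of other vertices. At most one cube $c_*$ has $\infty$ in its image. All other cubes are mapped into $B_0$.

Define $g_\ep=\tilde T_Q$ on each core. Parametrize the images under $g''$ of the remaining edges with constant speed. Then use Lemma \ref{repar} on the remaining faces and on the remaining cubes other than $c_*$. On $c_*$ use any homeomorphic extension onto $g''(c_*)$. Away from $c_*$, the map $g_\ep$ is $g''$ composed with a cell preserving homeomorphism which is bi-Lipschitz on each cube. So it is bi-Lipschitz on compact subsets of $\inte X\setminus c_*$.

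The energy of an affine face is controlled by the squared lengths of its edges. Hence Lemma \ref{repar}, \eqref{after}, \eqref{costeq} and \eqref{small} give
$$
\int_{Y\setminus c_*}|Dg_\ep|^2\le C\int_Y(E_m\circ\Phi)\,d\nu+C|Y|\le C\lambda|Y|+C\ep\le C\ep .
$$
Together with \eqref{affine} and $|Y|\le C\ep$ this shows that
\begin{equation}\label{conv}
\|g_\ep-f\|_{W^{1,2}(\inte X\setminus c_*)}\to0\quad\text{as }\ep\to0 .
\end{equation}

\step{Step 5. The exceptional cube}
Assume that $f$ satisfies $\INV$. Suppose that along a sequence $\ep\to0$ the cubes $c_*$ exist and converge to a point $a\in U$. After passing to a subsequence, choose $B=B(a,s)\subset\subset U$ such that $f$ satisfies $\INV$ for $B$ and $g_\ep\to f$ in $W^{1,2}(\partial B)$. Since $\infty\in g_\ep(B)$, the set $g_\ep(U\setminus\overline B)$ lies on the bounded side of the embedded sphere $g_\ep(\partial B)$, where the degree of $g_\ep|_{\partial B}$ is $\pm1$. By Lemma \ref{deg}, $\Deg(f,B,f(x))\ne0$ for a.e.\ $x\in U\setminus\overline B$. This contradicts $\INV$.

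So for small $\ep$ the cube $c_*$ misses any given compact subset of $U$. As $U$ was arbitrary, \eqref{conv} proves the ``only if'' part of Theorem \ref{main}.

\step{Step 6. Boundary values}
Assume first that $f_0=\id$. Extend $f_m$ and $f$ by the identity to a large ball. The properties listed at the start of Section \ref{grid} still hold. Let $U$ be a cube containing the $1$-neighbourhood of $\Omega$, so that $X$ is a box.

In Step 2 also fix a small $\alpha>0$ such that the part of the $2\alpha$-neighbourhood of $\Omega$ outside $\Omega$ has measure less than $\ep/\lambda$, and take $R$ much smaller than $\alpha$. Use only the cores of good blocks contained in $\Omega$. Add one more core: the union of the cubes of $X$ at distance at least $\alpha$ from $\Omega$. Its affine map is $T(x)=x+\xi$, and $P$ is the union of its edges. Then \eqref{small} remains valid.

At distance at least $\alpha/2$ from $\Omega$ we have $u=\Phi$, so $|T^{-1}\circ g-\id|<\delta r/10$ there. The image of the rest of $X$, and the sets $\tilde T_Q(Q_{j-1})$, stay at distance at least $\alpha/4$ from the new core. This replaces (G3).

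To obtain \eqref{omega} with $\hat g=g$, write $T^{-1}\circ g=(\Phi-\xi)\circ(\Phi^{-1}\circ g)$. The second factor is as close to the identity as we wish, so (T2) cuts it off in $P(\delta r)$. Replace the first factor by $\id+\vartheta\cdot(\Phi-\xi-\id)$, where $0\le\vartheta\le1$ is a cut-off function supported in $P(\delta r)$ and equal to $1$ on $P(3\delta r/4)$. This is a diffeomorphism when $M\delta$ is large.

Steps 3 and 4 now apply unchanged. Since $g_\ep=T$ near $\partial X$, we have $g_\ep(X)=T(X)$ and there is no exceptional cube. The maps $g_\ep-\xi$ therefore extend to bi-Lipschitz homeomorphisms of $\R^3$ which are the identity outside shrinking neighbourhoods of $\overline\Omega$, and they converge to $f$ in $W^{1,2}$.

Let $\phi_t$ be the flow of a smooth compactly supported vector field pointing transversally into the Lipschitz domain $\Omega$. Then $\phi_t(\overline\Omega)\subset\Omega$ for small $t>0$. For $\ep$ and $\alpha$ small in terms of $t$, the map $\phi_t\circ(g_\ep-\xi)\circ\phi_t^{-1}$ is the identity outside $\Omega$. A diagonal sequence gives the required $g_k$.

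For general $f_0$, apply this to $f_0^{-1}\circ f_m$. Conditions (a) and (b) are preserved, and so is \eqref{key} with $\varphi(t)$ replaced by $\inf_{s\le Lt}\varphi(s)$ for a suitable $L$. We get $\tilde g_k\to\tilde f=f_0^{-1}\circ f$ and put $g_k=f_0\circ\tilde g_k$. Since $J_{\tilde g_k}\to J_{\tilde f}>0$ in measure, small sets have uniformly small preimages under $\tilde g_k$, as in \eqref{pre}. By Lusin's theorem $Df_0\circ\tilde g_k\to Df_0\circ\tilde f$ in measure. Hence $g_k\to f$ in $W^{1,2}$. \qed

\section{Application to the class of weak limits}\label{appl}

\begin{proof}[Proof of Theorem \ref{char}]
Assume (i), with $\F$ or with $\G$. Then $J_f>0$ a.e., and Theorem \ref{main} gives the maps $g_k$. For sequences in $\mathcal A$ satisfying \eqref{key} with \eqref{phi} and \eqref{phi2}, the Jacobians converge weakly in $L^1$ to $J_f$ \cite[Section 3]{CDH}. So $\int_\Omega J_f=|\Omega'|$, and (ii) holds.

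Assume (ii). The nonnegative functions $J_{g_k}$ converge to $J_f$ in measure and have the same integral, so they converge in $L^1$. Pass to a subsequence for which $Dg_k\to Df$ a.e.\ and the functions $\sup_k|Dg_k|^2$ and $\sup_kJ_{g_k}$ are integrable. Then $\inf_kJ_{g_k}>0$ a.e. By the de la Vall\'ee Poussin theorem there is an increasing $A$ satisfying \eqref{A} such that $A(\sup_k|Dg_k|^2)$ and $A(\sup_kJ_{g_k})$ are integrable. Choose $t_i\to0$ with $|\{\inf_kJ_{g_k}<t_i\}|<2^{-i}$ and put
$$
\varphi(t)=A(t)+\sum_i(1-t/t_i)_+ .
$$
Then \eqref{phi} and \eqref{phi2} hold, and $\F(g_k)\to\F(f)<\infty$ by dominated convergence. This proves (i).

Finally, let $h$ be the a.e.\ inverse of $f$. It is defined a.e.\ in $\Omega'$ because $\int_\Omega J_f=|\Omega'|$. For bounded continuous $v$ and $V$, a change of variables gives
$$
\int_{\Omega'}\bigl(|g_k^{-1}-v|+|Dg_k^{-1}-V|\bigr)=\int_\Omega\bigl(J_{g_k}|x-v(g_k)|+|(\cof Dg_k)^T-J_{g_k}V(g_k)|\bigr).
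$$
The right-hand side converges to the same expression for $f$, which equals
$$
\int_{\Omega'}\bigl(|h-v|+|(Df)^{-1}\circ h-V|\bigr).
$$
This can be made arbitrarily small by the choice of $v$ and $V$. So $g_k^{-1}$ is a Cauchy sequence in $W^{1,1}(\Omega',\R^3)$ with limit $h$.
\end{proof}

\end{document}
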